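\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{quest}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Hecke operators on the $p$-adic projective line]{Hecke operators on the $p$-adic projective line: multiplicity one and algebraic spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

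\begin{abstract}
We prove multiplicity one and the algebraicity of Hecke eigenvalues in the analytic Langlands correspondence for $\PGL_2$ on the projective line over a $p$-adic field, with any number of parabolic points. For four points, we describe all but finitely many eigenvalues, away from the marked points, in terms of projective characters of elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kontsevich's formula}
For a curve over a finite field, a Hecke operator is a sum over the modifications of a vector bundle. For a curve over a local field $F$, the sum becomes an integral. The basic example is due to Kontsevich \cite{Ko}. Let $T$ be a monic cubic polynomial with distinct roots in $F$, and let $\Delta(x,y,z)$ be the discriminant of the quadratic polynomial
\[
c\mapsto T(c)-(c-x)(c-y)(c-z).
\]
Put $K=2|\Delta|^{-1/2}$ where $\Delta$ is a nonzero square, and $K=0$ elsewhere. The operators on $L^2(F)$ with kernels $K(x,\cdot,\cdot)$ commute, and their joint eigenfunctions can be normalized so that
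\begin{equation}\label{kont}
b(x)\,b(y)=\int_F K(x,y,z)\,b(z)\,dz.
\end{equation}
Thus each eigenfunction is its own eigenvalue, and the spectrum is simple. Kontsevich also observed that for non-archimedean $F$ the eigenvalues are algebraic numbers.

Formula \eqref{kont} belongs to the group $\PGL_2$ and the projective line with four marked points. The general theory, known as the analytic Langlands correspondence, has been developed by Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2,EFK3}. In \cite{EFK2}, the work closest to ours, they treat the projective line with any number of parabolic points. They show over every local field that the Hecke operators at rational points are compact, self-adjoint and commute, and for four points they prove Kontsevich's algebraicity statement. Over $\mathbb{C}$ they show that the spectrum is simple, and describe it by means of differential equations with real monodromy, in line with a proposal of Teschner \cite{Te}.

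Over a $p$-adic field these differential equations are not available. The expectations in this case are discussed by Braverman and Kazhdan \cite{BK}; see also \cite{BKPW}. We consider two basic questions.

\begin{quest}\label{Q1}
Over a $p$-adic field, is a Hecke eigenfunction determined up to a scalar by its eigenvalues, and can it be written down in terms of them?
\end{quest}

\begin{quest}\label{Q2}
Are the eigenvalues algebraic numbers?
\end{quest}

To our knowledge, both questions have been open for the projective line with five or more marked points. We answer them affirmatively for any number of points. As in Drinfeld's theory over finite fields \cite{Dr}, the answer to the first question involves the Hecke operators at all closed points of the curve, so we begin by constructing these.

\subsection{Hecke operators}\label{sec12}
From now on $F$ is a finite extension of $\Q_p$, with residue field of order $q$, and $G=\PGL_2(F)$. We write $n(u)=\mat1u01$ and $a(\lambda)=\mat\lambda001$, and let $N$ be the group of all $n(u)$. Let $\pi_0=L^2(F)$ be the unitary principal series given by
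\[
(\pi_0(g)\varphi)(gy)=|g'(y)|^{-1/2}\varphi(y),
\]
where $g'$ is the derivative of the M\"obius transformation $g$.

The marked points are $\infty$ and distinct points $t_1,\dots,t_m\in F$, where $m\geq3$. Put
\[
T(z)=\prod_{i=1}^m(z-t_i),\qquad r=m-2.
\]
To $t_i$ we attach an infinite-dimensional irreducible unitary representation $\pi_i$ of $G$. We assume that $\pi_1=\pi_2=\pi_0$; the others are arbitrary and may, for instance, be supercuspidal. The case in which every $\pi_i$ equals $\pi_0$ will be called the \emph{parabolic case}. It is the setting of \cite{EFK2}, while general representations at the marked points are considered in \cite{EFK3}.

Let $\Pi$ be the tensor product of the spaces of smooth vectors of the $\pi_i$. It carries an action of $G^m$, and we embed $G$ diagonally. Let $\Hi$ be the Hilbert space obtained by completing $\Pi$ with respect to the positive semi-definite form
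\begin{equation}\label{form}
(f,f')=\int_{F^\times}\int_F\langle n(u)a(\lambda)f,f'\rangle\,|\lambda|^{-1/2}\,du\,d^\times\lambda,
\end{equation}
and let $[f]\in\Hi$ be the image of $f$. By Frobenius reciprocity, $\Hi$ is a completion of the $G$-coinvariants of $\Pi\otimes\pi_0$, the last factor belonging to the point $\infty$.

Let $\Po_d$ be the set of monic polynomials $P\in F[z]$ of degree $d$ that are coprime to $T$, and let $\Po=\bigcup_d\Po_d$. For $P\in\Po_d$, let $M_P$ be the variety of polynomial matrices $g=\mat ABCD$ with $\det g=(-1)^dP$, with $C$ and $D$ coprime, and of the following shape:
\begin{itemize}
\item if $d=2k$, then $A,D$ are monic of degree $k$, $\deg B\leq k$ and $\deg C\leq k-1$;
\item if $d=2k+1$, then $B,C$ are monic of degrees $k+1,k$, and $\deg A,\deg D\leq k$.
\end{itemize}
These matrices describe the modifications of a rank two bundle along the divisor of $P$. They act on $\Pi$ through $(g(t_1),\dots,g(t_m))\in G^m$. The bottom row identifies $N\backslash M_P$ with an open subset of a $d$-dimensional affine space, and we set
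\begin{equation}\label{defH}
H_P[f]=\int_{N\backslash M_P}[gf]\,d\mu(g),\qquad d\mu=\frac{dC\,dD}{|\Res(C,D)|},
\end{equation}
where $\Res$ denotes the resultant. We abbreviate $H_x=H_{z-x}$. In the parabolic case, $H_x$ is the operator studied in \cite{EFK2}; see \eqref{EFK} below.

\begin{theorem}\label{thm1}
The integral \eqref{defH} converges absolutely and defines a bounded self-adjoint operator $H_P$ on $\Hi$, which is compact if $\deg P\geq1$. We have $H_PH_{P'}=H_{PP'}$ for all $P,P'\in\Po$.
\end{theorem}

\subsection{Spectral decomposition}
Let $\Sigma$ be the set of joint eigenvalues of the operators $H_P$. Each $\beta\in\Sigma$ is a completely multiplicative function $\Po\to\mathbb{R}$, and we write $\beta(x)=\beta(z-x)$. We equip $\Po_r$ with a suitable constant multiple $d^*Q$ of the measure $dQ/\prod_i|Q(t_i)|$.

\begin{theorem}\label{thm2}
The following statements hold.
\begin{enumerate}
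\item For each $f\in\Pi$, the vector $[f]$ is a \emph{finite} sum of joint eigenvectors.
\item Every joint eigenspace is one-dimensional. More precisely, there is a unitary isomorphism $v\mapsto\widehat v$ from $\Hi$ to $L^2(\Po_r,d^*Q)$ that takes the eigenspace of $\beta\in\Sigma$ to the line spanned by $Q\mapsto\beta(Q)$. In particular, these functions form an orthogonal basis, and $\beta$ is determined by its values at irreducible polynomials of degree at most $m-2$.
\item For $\beta\in\Sigma$, the function $x\mapsto\beta(x)$ is locally constant on $F\setminus\{t_1,\dots,t_m\}$. Near $t_i$ it equals $W(t_i-x)$ for some $W$ in the Kirillov model of $\pi_i$. For large $|x|$ it equals $|x|^{1/2}((1-q^{-1})\log_q|x|+c_\beta)$ for some constant $c_\beta$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm3}
In the parabolic case, the values of each $\beta\in\Sigma$ generate a finite extension of $\Q(\sqrt q)$. Every conjugate of $\beta$ over $\Q(\sqrt q)$ again belongs to $\Sigma$.
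\end{theorem}

These theorems settle Questions \ref{Q1} and \ref{Q2}. The isomorphism in Theorem \ref{thm2} is obtained by restricting the Kirillov model of $\Pi$ to the hyperplane $\xi_1+\dots+\xi_m=0$. In this model, the value of $H_P[f]$ at $Q$ is an integral whose integrand depends only on the product $PQ$ (Proposition \ref{exchange}). This replaces the symmetry of the kernel in \eqref{kont}.

\begin{remark}
Over finite fields, the expression of an eigenform as a product of eigenvalues over a divisor is the Whittaker expansion used by Drinfeld \cite{Dr}. Its counterpart for differential operators is Sklyanin's separation of variables \cite{Sk}, and the two were related by Frenkel \cite{Fr}; see \cite{Te,AT,KO} for further developments. For three representations, Blomer, Jana and Nelson \cite[\S2]{BJN} use Bruhat coordinates and Fourier inversion to write an invariant trilinear form as an integral of Kirillov functions along a linear relation. We use the same technique in \S\ref{sec32} and \S\ref{sec33}. The compactness argument in \S\ref{sec25} follows \cite{EFK2}, and Lemma \ref{infinity} is an exact version of an asymptotic formula found there.
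\end{remark}

\begin{remark}
For $m\geq4$, we do not claim that the operators $H_x$ at rational points alone have simple spectrum. Theorem \ref{thm3} does of course apply to all their eigenvalues.
\end{remark}

\subsection{An application}
The finiteness in Theorem \ref{thm2}(1) forces all but finitely many eigenfunctions to oscillate rapidly, and then $p$-adic stationary phase is exact. We use this to find the shape of the solutions of \eqref{kont}. Let $m=3$, and for each square class $\delta$ of $F^\times$ consider the elliptic curve
\[
E_\delta:\ \delta Y^2=T(X).
\]
Let $\log$ be the logarithm near the origin of $E_\delta(F)$ attached to $dX/Y$. Let $\psi$ be an unramified additive character of $F$. The Weil index $\gamma(c)$ is the eighth root of unity for which the integral of $\psi(c\tau^2)$ over any sufficiently large ball about $0$ equals $\gamma(c)|2c|^{-1/2}$ \cite{We}.

\begin{theorem}\label{thm4}
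Consider the parabolic case with $m=3$, and let $\Omega\subset F\setminus\{t_1,t_2,t_3\}$ be compact. There are compact open sets $\U_\delta\subset E_\delta(F)$, containing $X^{-1}(\Omega)$ and no $2$-torsion point, with the following property. With finitely many exceptions, each $\beta\in\Sigma$ either vanishes on $\Omega$ or satisfies
\[
\beta(x)=\sum_{\substack{u\in E_\delta(F)\\X(u)=x}}\Big|\frac{Y(u)}{2\kappa}\Big|^{1/2}\chi(u)\qquad(x\in\Omega)
\]
for some $\delta$, some $\kappa\in F^\times$ and some function $\chi$ of modulus one on $\U_\delta$. This function satisfies $\chi(u+e)=\psi(\kappa\log e)\chi(u)$ for $e$ near the origin, and
\begin{equation}\label{proj}
\chi(u)\chi(u')=\gamma\big(-\kappa\delta\,Y(u)Y(u')Y(u+u')\big)\,\chi(u+u')
\end{equation}
whenever $u,u',u\pm u'\in\U_\delta$.
\end{theorem}

The second alternative occurs infinitely often if $\Omega$ has positive measure, since the restrictions of the $\beta$ span a dense subspace of $L^2(\Omega)$. We do not determine exactly which $\chi$ occur.

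\section{Results on Hecke operators}

After fixing notation, we realize $\Hi$ in \S\ref{sec22} in such a way that $H_P$ becomes an average of unitary operators. The measure in this average is studied in \S\ref{sec23} and shown to be finite in \S\ref{sec24}. Theorem \ref{thm1} is proved in \S\ref{sec25}.

\subsection{Notation}
Let $\mathfrak o$ be the ring of integers of $F$ and $\mathfrak p$ its maximal ideal. The absolute value is normalized, the measure $dx$ gives $\mathfrak o$ volume one, and $d^\times x=dx/|x|$. Integrals over a variety are taken over its $F$-points. A birational map over $F$ that preserves a volume form up to sign also preserves the associated measure. Both conditions on the map may be checked over an extension of $F$. We put
\[
w=\mat0110,\qquad w_x=\mat0{z-x}10.
\]

\subsection{A model for \texorpdfstring{$\Hi$}{H}}\label{sec22}
Let $\pi'$ be the Hilbert space tensor product of $\pi_3,\dots,\pi_m$, regarded as a representation of $G^m$. For $y=(y_1,y_2)\in F^2$ with $y_1\neq y_2$, let $b_y\in G$ be the affine map with $b_yy_1=0$ and $b_yy_2=1$.

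\begin{lemma}\label{model}
The integral \eqref{form} converges absolutely and is positive semi-definite. The space $\Hi$ may be identified with $\pi'$ in such a way that
\begin{equation}\label{bracket}
[f_1\otimes f_2\otimes f_*]=\int_{F^2}\frac{f_1(y_1)f_2(y_2)}{|y_1-y_2|^{1/2}}\,\pi'(b_y)f_*\,dy.
\end{equation}
Moreover, $[n(u)a(\lambda)f]=|\lambda|^{1/2}[f]$.
\end{lemma}

\begin{proof}
Smooth vectors of $\pi_0$ are $O((1+|y|)^{-1})$, so \eqref{bracket} converges absolutely. In the inner product of two such integrals, with variables $y$ and $y'$, substitute $y_i'=u+\lambda y_i$. Then $dy'=|y_1-y_2|\,du\,d\lambda$ and $b_{y'}^{-1}b_y=n(u)a(\lambda)$, and we obtain \eqref{form} together with its absolute convergence. Taking $f_1$ and $f_2$ supported near $0$ and $1$, we see that every smooth vector of $\pi'$ has the form \eqref{bracket}. The last assertion follows by a change of variables.
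\end{proof}

For $g=(g_i)\in G^m$ and generic $y$, write $gy=(g_1y_1,g_2y_2)$ and
\[
j(g,y)=\Big|\frac{g_1'(y_1)\,g_2'(y_2)\,(y_1-y_2)}{g_1y_1-g_2y_2}\Big|^{1/2},\qquad
\varrho(g,y)=j(g,y)\,\pi'(b_{gy}\,g\,b_y^{-1}).
\]
Then
\begin{equation}\label{cocycle}
\varrho(gh,y)=\varrho(g,hy)\varrho(h,y),\qquad\varrho(n(u)a(\lambda),y)=|\lambda|^{1/2},
\end{equation}
and the same relations hold for $j$. Substituting $y\mapsto gy$ in \eqref{bracket} gives
\begin{equation}\label{gf}
[g(f_1\otimes f_2\otimes f_*)]=\int_{F^2}\frac{f_1(y_1)f_2(y_2)}{|y_1-y_2|^{1/2}}\,\varrho(g,y)\,\pi'(b_y)f_*\,dy.
\end{equation}

\subsection{Measures}\label{sec23}
Let $R_d$ be the affine space of rows $(C,D)$ of the shape prescribed in \S\ref{sec12}. It has dimension $d$ and carries the volume form $\omega_d=dC\,dD/\Res(C,D)$. For coprime $C$ and $D$, the condition $\det g=(-1)^dP$ is a system of $d$ linear equations in the $d+1$ free coefficients of $A$ and $B$. The solutions of the homogeneous system are the scalar multiples of $(C,D)$. Hence $M_P$ is an $N$-torsor over the set of coprime rows. We give it the volume form $du\wedge\omega_d$, and denote the associated measure by $dg$.

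\begin{lemma}\label{coords}
Let $P=\prod_{l=1}^d(z-x_l)$ over an extension of $F$. The map
\begin{equation}\label{word}
(u,s_d,\dots,s_1)\mapsto n(u)\,w_{x_d}n(s_d)\cdots w_{x_1}n(s_1)
\end{equation}
is birational onto $M_P$. It pulls back $\omega_d$ to $\pm ds_1\wedge\dots\wedge ds_d$.
\end{lemma}

\begin{proof}
The product has the required shape and determinant. By induction, it suffices to treat the map $R_d\times\mathbb{A}^1\to R_{d+1}$ given by
\[
((C,D),s)\mapsto(C,D)\,w_xn(s)=(D,\,(z-x)C+sD).
\]
It is birational, because $s$ is recovered by evaluating at $x$. Its Jacobian is $\pm D(x)$, and
\[
\Res(D,(z-x)C+sD)=\pm D(x)\Res(C,D).
\]
It therefore pulls back $\omega_{d+1}$ to $\pm\omega_d\wedge ds$.
\end{proof}

Put $\epsilon=(-1)^d$. The following maps are defined over $F$, and their effect on the measures can be read off from \eqref{word}.
\begin{enumerate}
\item[(a)] Right translation by $N$ preserves $\mu$.
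\item[(b)] The map taking $g$ to $\epsilon$ times its adjugate preserves $dg$, since it reverses the word \eqref{word} and changes the signs of the parameters. It induces inversion in $G^m$.
\item[(c)] In $G^m$ we have $g\,a(\lambda)=a(\lambda^\epsilon)\tilde g$, where $\tilde g\in M_P$ arises by multiplying $s_1,s_2,\dots,s_d,u$ alternately by $\lambda^{-1}$ and $\lambda$. Thus
\[
d\mu(\tilde g)=|\lambda|^{(\epsilon-1)/2}d\mu(g),\qquad d\tilde g=|\lambda|^{-(\epsilon+1)/2}dg.
\]
\item[(d)] Choose a rational section of $M_{P'}\to N\backslash M_{P'}$. Then multiplication
\[
(N\backslash M_P)\times(N\backslash M_{P'})\to N\backslash M_{PP'}
\]
is birational and carries $\mu\times\mu$ to $\mu$. Indeed, it is concatenation of words, up to a translation of the parameter $s_1$ of the first word by a function of the second.
\end{enumerate}

\subsection{Convergence}\label{sec24}
Put
\begin{equation}\label{average}
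\nu(P)=\int_{N\backslash M_P}j(g,y)\,d\mu(g),\qquad
H_P=\int_{N\backslash M_P}\varrho(g,y)\,d\mu(g).
\end{equation}
The second integral converges strongly, and has norm at most $\nu(P)$, as soon as $\nu(P)$ is finite.

\begin{lemma}\label{finite}
We have $\nu(P)<\infty$. Both integrals in \eqref{average} are independent of $y$ and completely multiplicative in $P$.
\end{lemma}

\begin{proof}
We first prove the last two assertions. The argument applies to $\nu$, with values in $(0,\infty]$, and will apply to $H_P$ once finiteness is known. Invariance under translations of $y$ follows from (a). By \eqref{cocycle} and (c), we have
\[
\varrho(g,\lambda y)\,d\mu(g)=\varrho(\tilde g,y)\,d\mu(\tilde g),
\]
and likewise for $j$. This gives invariance under dilations, and hence independence of $y$. Multiplicativity then follows from (d) and \eqref{cocycle}.

For $d=1$ and $y=(0,1)$, we find
\[
\nu(z-x)=\int_F\Big|\frac{(t_1-x)(t_2-x)}{s(s+1)((t_1-t_2)s+t_1-x)}\Big|^{1/2}ds.
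\]
This is finite, because the cubic in the denominator has distinct roots. By multiplicativity, the analogue of $\nu(P)$ is finite over every finite extension of $F$ in which $P$ splits.

To descend to $F$, observe that $j(g,y)\,d\mu=|\eta|^{1/2}$ for a nonzero rational section $\eta$, defined over $F$, of the square of the canonical bundle of $R_d$. By Hironaka's theorem \cite{Hi}, there is a smooth projective $F$-variety $Z$, birational to $R_d$, on which the divisor of $\eta$ has simple normal crossings. Suppose that a component had multiplicity at most $-2$. Choose a point lying on this component and on no other, and a finite extension of $F$ over which the point is defined and $P$ splits. Over that extension the integral would diverge, a contradiction. So near each point of the compact space $Z(F)$, our measure is $O(\prod_l|u_l|^{-1/2}\,du)$ in suitable local coordinates. Its total mass is therefore finite.
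\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{sec25}
By \eqref{gf} and Lemma \ref{finite}, we have
\begin{equation}\label{bochner}
\int_{N\backslash M_P}\|[gf]\|\,d\mu(g)\leq c_f\,\nu(P),
\end{equation}
with $c_f$ independent of $P$, and \eqref{defH} agrees with the operator in \eqref{average}. This proves convergence, boundedness and multiplicativity.

Inserting \eqref{form}, we obtain the absolutely convergent integral
\begin{equation}\label{coeff}
\langle H_P[f],[f']\rangle=\int_{F^\times}\int_{M_P}\langle a(\lambda)gf,f'\rangle\,|\lambda|^{1/2}\,dg\,d^\times\lambda.
\end{equation}
By (b) and the substitution $\lambda\mapsto\lambda^{-1}$, this is the integral of $\langle f,g\,a(\lambda)f'\rangle|\lambda|^{-1/2}$. By (c), it is also the integral of $\langle f,a(\lambda^\epsilon)\tilde gf'\rangle|\lambda^\epsilon|^{1/2}$ with respect to $d\tilde g\,d^\times\lambda$. This equals $\langle[f],H_P[f']\rangle$, so $H_P$ is self-adjoint.

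Now let $d\geq1$. Over an algebraic closure of $F$, let $V_k$ be the Zariski closure of the image of $M_{P^k}$ in $\PGL_2^m$. By Lemma \ref{coords}, $V_k$ is irreducible and $V_kV_1\subseteq V_{k+1}$. Choose $k$ with $\dim V_k=\dim V_{k+1}$. Then $V_kg=V_{k+1}$ for all $g\in V_1$, so the stabilizer of $V_k$ under right multiplication contains $V_1V_1^{-1}$. By \eqref{word}, it contains all $n(u)$ and all $w_{x_d}n(s)w_{x_d}^{-1}$. Its Lie algebra thus contains
\[
\mathbf e=\big(\mat0100\big)_i,\qquad\mathbf f=\big(\mat00{c_i}0\big)_i,\qquad c_i=(t_i-x_d)^{-1}.
\]
The $c_i$ are distinct and nonzero. Applying $\operatorname{ad}[\mathbf e,\mathbf f]$ repeatedly to $\mathbf e$ and to $\mathbf f$, and using the Vandermonde determinant, we see that these two elements generate $\mathfrak{sl}_2^m$. Hence $V_k=\PGL_2^m$.

It follows that the rational map
\[
N\backslash M_{P^k}\to\PGL_2^r,\qquad g\mapsto(b_{gy}\,g(t_i)\,b_y^{-1})_{i\geq3}
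\]
is dominant, and so is a submersion outside a null set. It pushes the finite measure $j\,d\mu$ forward to a measure with a density $\phi\in L^1(G^r)$, and $H_P^k=\pi'(\phi)$. Since $\pi'$ is admissible, functions in $C_c^\infty(G^r)$ act by operators of finite rank. Thus $H_P^k$ is compact, and so is the self-adjoint operator $H_P$. \qed

\subsection{An explicit formula in the parabolic case}\label{sec26}
Here $\Hi=L^2(F^r)$. We regard $v\in\Hi$ as a function of $(0,1,y_3,\dots,y_m)$, and extend it to $F^m$ by the rule
\[
v(u+\lambda y_1,\dots,u+\lambda y_m)=|\lambda|^{-(m-1)/2}v(y_1,\dots,y_m).
\]
Then \eqref{bracket} reads
\begin{equation}\label{orbit}
[f](y_1,\dots,y_m)=\int_{F^2}f(u+\lambda y_1,\dots,u+\lambda y_m)\,|\lambda|^{(m-3)/2}\,du\,d\lambda.
\end{equation}
Taking the adjoint in \eqref{average} with $g=w_xn(s)$ and $y=(0,1)$, we obtain
\begin{equation}\label{EFK}
H_xv(y_1,\dots,y_m)=|T(x)|^{1/2}\int_Fv\Big(\frac{t_1-x}{y_1+s},\dots,\frac{t_m-x}{y_m+s}\Big)\frac{ds}{\prod_i|y_i+s|},
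\end{equation}
with absolute convergence almost everywhere. Up to the sign of $s$, this is the formula for the Hecke operator in \cite{EFK2}.

\section{Spectral results}

We prove Theorems \ref{thm2} and \ref{thm3} in \S\ref{sec34} and \S\ref{sec35}. Finiteness comes from \S\ref{sec31}, and multiplicity one from \S\ref{sec32} and \S\ref{sec33}.

\subsection{Hecke operators near infinity}\label{sec31}
Let $f\in\Pi$, and choose $\ell\geq1$ so that $f$ is fixed by the principal congruence subgroup of level $\mathfrak p^\ell$ in each factor of $G^m$. In $G$ we have $wn(s)=n(1/s)\,a(-s^{-2})\mat10{1/s}1$, so
\begin{equation}\label{tail}
wn(s)f=n(1/s)\,a(-s^{-2})f\qquad(|s|\geq q^\ell).
\end{equation}
For $|s|<q^\ell$, the vector $wn(s)f$ takes only finitely many values.

\begin{lemma}\label{infinity}
There is a vector $v_f\in\Hi$ such that, for all sufficiently large $|x|$,
\[
|x|^{-1/2}H_x[f]=v_f+(1-q^{-1})\log_q|x|\cdot[f].
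\]
\end{lemma}

\begin{proof}
Let $h=(a(1-t_i/x))_i\in G^m$. Then $w_x$ acts as $a(-x)hw$, so
\[
|x|^{-1/2}H_x[f]=\int_F[h\,wn(s)f]\,ds.
\]
For large $|x|$, the element $h$ fixes $f$ and each vector $wn(s)f$ with $|s|<q^\ell$. The contribution of these $s$ is thus independent of $x$.

Write $\mathbf n(u)=(n(t_iu))_i\in G^m$. For $|s|\geq q^\ell$, formula \eqref{tail} gives
\[
h\,wn(s)f=n(1/s)\,a(-s^{-2})\,\mathbf n(s/x)f.
\]
By Lemma \ref{model}, these $s$ contribute
\[
\int_{|u|\geq q^\ell/|x|}[\mathbf n(u)f]\,d^\times u.
\]
The integrand equals $[f]$ for small $u$, and each set $\{|u|=q^l\}$ has measure $1-q^{-1}$.
\end{proof}

\subsection{The Kirillov model}\label{sec32}
We use the following standard facts \cite[\S2]{JL}. Each $\pi_i$ has a Whittaker model, consisting of functions on $G$ with $W(n(u)g)=\psi(u)W(g)$. The functions $W(\xi)=W(a(\xi))$ on $F^\times$ form the Kirillov model. This model contains $C_c^\infty(F^\times)$, and can be normalized so that the inner product is that of $L^2(F^\times,d^\times\xi)$. Its elements are bounded and vanish for large $|\xi|$. Their germs at $0$ are exactly the germs of a space $\mathcal G_i$ of functions on $F^\times$, which has dimension at most two and is stable under dilations. For $\pi_0$ we have $W(\xi)\ll|\xi|^{1/2}(1+|\log|\xi||)$.

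For $f\in\Pi$, let $W_f$ be the corresponding function on $G^m$ or on $(F^\times)^m$. For a polynomial $R$, put
\[
\xi(R)=\big(R(t_i)/T'(t_i)\big)_{1\leq i\leq m}.
\]
If $\deg R\leq m-1$, then $\sum_i\xi_i(R)$ is the coefficient of $z^{m-1}$ in $R$, by Lagrange interpolation. So $\xi$ identifies the polynomials of degree at most $r$ with the hyperplane $\sum_i\xi_i=0$. We define
\begin{equation}\label{hat}
\widehat f(Q)=\int_{F^\times}W_f(\lambda\,\xi(Q))\,|\lambda|^{-1/2}\,d^\times\lambda\qquad(Q\in\Po_r).
\end{equation}
The integral converges absolutely, thanks to the first two factors.

\begin{lemma}\label{unitary}
For a suitable normalization of $d^*Q$, the map $[f]\mapsto\widehat f$ extends to a unitary isomorphism $v\mapsto\widehat v$ from $\Hi$ to $L^2(\Po_r,d^*Q)$.
\end{lemma}

\begin{proof}
Let $f$ and $f'$ be pure tensors, and put $h_i(\xi)=W_i(\lambda\xi)\overline{W_i'(\xi)}/|\xi|$. The $h_i$ are bounded in $L^1(F)$ uniformly in $\lambda$, and
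\[
\|h_1\|_2\|h_2\|_2\ll\min(1,|\lambda|)(1+|\log|\lambda||)^2.
\]
The function $u\mapsto\langle n(u)a(\lambda)f,f'\rangle$ is the product of the Fourier transforms of the $h_i$. Its integral is therefore $(h_1*\dots*h_m)(0)$, and
\[
(f,f')=\int_{F^\times}\int_{\sum\xi_i=0}W_f(\lambda\xi)\overline{W_{f'}(\xi)}\,\frac{d\xi}{\prod_i|\xi_i|}\,|\lambda|^{-1/2}\,d^\times\lambda.
\]
The bound above shows that this converges absolutely. Write $\xi=\lambda'\xi(Q)$ with $Q$ monic. Then $d\xi/\prod|\xi_i|$ becomes $|\lambda'|^{-1}d^\times\lambda'\,d^*Q$, which fixes our normalization. Replacing $\lambda$ by $\lambda/\lambda'$, we get $(f,f')=\langle\widehat f,\widehat{f'}\rangle$. Since $W_f$ can be any element of $C_c^\infty((F^\times)^m)$, the image contains $C_c^\infty(\Po_r)$.
\end{proof}

\subsection{An exchange identity}\label{sec33}
For a coprime row $\rho\in R_r$ and $P\in\Po_r$, let $g_{P,\rho}\in M_P$ be a matrix with bottom row $\rho$.

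\begin{prop}\label{exchange}
For $\rho$ outside a null set, we have
\[
\widehat{g_{P,\rho}f}(Q)=\widehat{g_{Q,\rho}f}(P)
\]
for all $f\in\Pi$ and all $P,Q\in\Po_r$.
\end{prop}

\begin{proof}
We may assume that $C$ is coprime to $DT$ and has the largest degree allowed. Write $g_{P,\rho}=\mat ABCD$ and $\epsilon=(-1)^r$. For a scalar $c$, we have
\[
a(c)\begin{pmatrix}A&B\\C&D\end{pmatrix}=n\Big(\frac{cA}C\Big)\begin{pmatrix}0&-\epsilon cP/C\\C&D\end{pmatrix}.
\]
We use this at $z=t_i$, with $c=\lambda\xi_i(Q)$. The last matrix then depends on $P$ and $Q$ only through $PQ$. The unipotent matrices contribute to \eqref{hat} the factor $\psi(\lambda S)$, where
\[
S=\sum_{i=1}^m\frac{Q(t_i)A(t_i)}{T'(t_i)C(t_i)}.
\]
It remains to show that $S$ depends only on $PQ$ and $\rho$.

By the residue theorem, $-S$ is the sum of the residues of $QA\,dz/(TC)$ at the zeros of $C$ and at infinity. We have
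\[
\frac{QA}{TC}=\frac{\epsilon PQ}{TCD}+\frac{QB}{TD},
\]
and the last term is regular at the zeros of $C$. So the residues at those zeros depend only on $PQ$ and $\rho$. If $r$ is odd, then $QA/(TC)=O(z^{-2})$ and the residue at infinity vanishes. If $r$ is even, then $Q$, $A$ and $T$ are monic and $\deg A=\deg C+1$. The residue at infinity is then minus the reciprocal of the leading coefficient of $C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\label{sec34}

\begin{proof}[Proof of (1)]
Choose $x,x'$ large with $|x'|=q|x|$, and put
\[
L=(1-q^{-1})^{-1}\big(|x'|^{-1/2}H_{x'}-|x|^{-1/2}H_x\big).
\]
By Lemma \ref{infinity}, we have $L[f]=[f]$. By Theorem \ref{thm1}, $L$ is compact and commutes with every $H_P$. Hence $\ker(L-1)$ is finite-dimensional and stable under the commuting self-adjoint operators $H_P$, so it is spanned by joint eigenvectors.
\end{proof}

Since the vectors $[f]$ are dense, $\Hi$ has an orthogonal basis of joint eigenvectors. For the rest of the proof, let $v\neq0$ have eigenvalue $\beta$. Choosing $f$ with $\langle[f],v\rangle\neq0$ and pairing Lemma \ref{infinity} with $v$, we obtain the formula for large $|x|$ in (3).

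\begin{proof}[Proof of (2)]
By the formula just proved, $\beta(Q)\neq0$ whenever $Q$ has $r$ distinct and sufficiently large roots in $F$. Such $Q$ form a set of positive measure. The function $\beta$ is measurable by \eqref{average}, and $|\beta|\leq\nu$.

Let $\phi,\phi'$ be bounded measurable functions on $\Po_r$, supported in a set of finite measure on which $\nu$ is bounded. By Lemma \ref{finite}, countably many such sets exhaust $\Po_r$. The expression
\[
I_{v'}(\phi,\phi')=\int_{\Po_r}\phi(P)\int_{\Po_r}\phi'(Q)\,\widehat{H_Pv'}(Q)\,d^*Q\,d^*P
\]
is a continuous linear functional of $v'\in\Hi$. For $v'=[f]$, it equals
\[
\int_{\Po_r}\int_{\Po_r}\int_{R_r}\phi(P)\phi'(Q)\,\widehat{g_{P,\rho}f}(Q)\,d\mu(\rho)\,d^*Q\,d^*P,
\]
which converges absolutely by \eqref{bochner}, Lemma \ref{unitary} and the Cauchy--Schwarz inequality. By Proposition \ref{exchange}, this is symmetric in $\phi$ and $\phi'$. By density, $I_{v'}$ is symmetric for every $v'$. For $v'=v$, this says that
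\[
\int\phi\,\beta\cdot\int\phi'\,\widehat v=\int\phi'\beta\cdot\int\phi\,\widehat v.
\]
Fix $\phi$ with $\int\phi\beta\neq0$, and let $\phi'$ vary. It follows that $\widehat v$ is a constant multiple of $\beta$ almost everywhere. The remaining assertions follow from this and Lemma \ref{unitary}.
\end{proof}

\begin{proof}[Proof of (3)]
Choose a pure tensor $f$ with $\langle[f],v\rangle\neq0$. By (1) and (2), we have $[f]=v_1+\dots+v_k$ with linearly independent eigenvectors $v_l$, where $v_1$ is a multiple of $v$. Choose $\phi\in C_c^\infty(\Po_r)$ such that $\int\phi\,\widehat{v_l}$ equals $1$ for $l=1$ and $0$ otherwise. Then
\begin{equation}\label{betaint}
\beta(x)=\int_F\int_{\Po_r}\phi(Q)\,\widehat{w_xn(s)f}(Q)\,d^*Q\,ds.
\end{equation}
Put $\xi=\xi((z-x)Q)$, so that $\xi_i=(t_i-x)\xi_i(Q)$ and $\sum\xi_i=1$. By \eqref{hat} and \eqref{tail},
\[
\widehat{w_xn(s)f}(Q)=
\begin{cases}
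\displaystyle\int_{F^\times}W_{wn(s)f}(\lambda\xi)\,|\lambda|^{-1/2}d^\times\lambda,&|s|<q^\ell,\\[3mm]
\displaystyle|s|^{-1}\int_{F^\times}\psi(-\lambda s)\,W_f(\lambda\xi)\,|\lambda|^{-1/2}d^\times\lambda,&|s|\geq q^\ell.
\end{cases}
\]
Only finitely many Kirillov functions occur here, and they are invariant under a common open subgroup of $\mathfrak o^\times$. So the expression is locally constant in $x$, uniformly in $s$ and $Q$. Hence $\beta$ is locally constant.

Now let $x$ be close to $t_i$. The factors other than the $i$-th are independent of $x$, and for $Q$ in the support of $\phi$ they confine $\lambda$ to a bounded set. On a punctured neighbourhood of $t_i$ that does not depend on $\lambda$, $s$ or $Q$, the integrand is therefore an element of $\mathcal G_i$ evaluated at $t_i-x$. As $\mathcal G_i$ is finite-dimensional, the same is true of \eqref{betaint}.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}\label{sec35}
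We need a variant of the rationality theorems of Igusa and Denef (cf.\ \cite{De}), and recall the standard argument.

\begin{lemma}\label{igusa}
Let $J,h_1,\dots,h_l$ be nonzero rational functions on $F^k$. If the integral of $|J|^{1/2}$ over the set where all $|h_i|\leq1$ is finite, then it lies in $\Q(\sqrt q)$.
\end{lemma}

\begin{proof}
Pass to a smooth projective model on which the divisors of $J$, the $h_i$ and the volume form together have simple normal crossings. Its $F$-points can be partitioned into finitely many coordinate boxes, on each of which the absolute values of these functions and of the volume form are powers of $q$ times monomials in the absolute values of the coordinates. The integral is thus a finite combination, with coefficients in $\Q(\sqrt q)$, of convergent sums $\sum_{\mathbf k}q^{-L(\mathbf k)/2}$. Here $L$ is an integral linear form, and $\mathbf k$ runs over the lattice points of a rational polyhedron. Such a set of lattice points is a finite disjoint union of translates of finitely generated free commutative monoids. Summing geometric series completes the proof.
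\end{proof}

Let $f\in\Pi$ be the characteristic function of a product of balls in $F^m$. By the proof of Lemma \ref{model}, the corresponding vectors $[f]$ span a dense subspace of $\Hi$. If we write out the inner product in \eqref{coeff} as an integral over $F^m$, and use $(u,C,D)$ as coordinates on $M_P$, we obtain an integral of the kind in Lemma \ref{igusa}. Hence
\begin{equation}\label{moments}
\langle H_P[f],[f]\rangle\in\Q(\sqrt q)\qquad(P\in\Po).
\end{equation}

By Theorem \ref{thm2}(1), the span $V$ of all the vectors $H_P[f]$ is finite-dimensional. Choose a basis of the form $e_k=H_{P_k}[f]$. We have
\[
\langle H_Pe_k,e_l\rangle=\langle H_{PP_kP_l}[f],[f]\rangle\in\Q(\sqrt q)
\]
by \eqref{moments}. The case $P=1$ gives the Gram matrix, which is invertible. So in this basis all the $H_P$ have matrices with entries in $\Q(\sqrt q)$, and they generate a finite-dimensional commutative algebra over that field.

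Every $\beta\in\Sigma$ occurs in such a space $V$, since its eigenvector is not orthogonal to every $[f]$. Its values then lie in a homomorphic image of this algebra in $\mathbb{C}$, which is a finite extension of $\Q(\sqrt q)$. Finally, applying an automorphism $\sigma$ of $\mathbb{C}$ over $\Q(\sqrt q)$ to the coordinates of the eigenvector gives an eigenvector in $V$ with eigenvalue $\sigma\circ\beta$. \qed

\section{An application: proof of Theorem \ref{thm4}}

We first recover \eqref{kont} in our normalization; cf.\ \cite{Ko,EFK2}. In the notation of \S\ref{sec26}, a vector $v\in\Hi$ is a homogeneous function of degree $-1$ on the plane $F^3/F(1,1,1)$. Let $a_2$ be the coefficient of $z^2$ in $T$, and put
\[
\mathbf y(y)=\big(t_i^2+(y+a_2)t_i\big)_i,\qquad\varphi(y)=v(\mathbf y(y)).
\]
Up to a scalar, $v\mapsto\varphi$ is a unitary map onto $L^2(F)$. Let $\mathcal D$ be the space of locally constant functions on $F$ that are a constant multiple of $1/|y|$ for large $y$. The affine group acts freely and properly, with compact quotient, on the complement of the diagonal line in $F^3$. By \eqref{orbit}, every element of $\mathcal D$ therefore corresponds to some $[f]$. Theorem \ref{thm2} now shows:
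\begin{equation}\label{orth}
\text{\emph{a finite subset of $\mathcal D$ is orthogonal to all but finitely many eigenspaces.}}
\end{equation}

Modulo $(1,1,1)$, the point with coordinates $y_i=(t_i-y)^{-1}$ equals $-\mathbf y(y)/T(y)$. We evaluate \eqref{EFK} at this point, and substitute $s=1/(y-c)$. Then $y_i+s=s(t_i-c)/(t_i-y)$, and modulo $(1,1,1)$ we have
\[
\Big(\frac{t_i-x}{y_i+s}\Big)_i=-\frac{(c-x)(c-y)}{s\,T(c)}\,\mathbf y(z),\qquad\text{where }(c-x)(c-y)(c-z)=T(c).
\]
It follows that
\[
|T(x)|^{-1/2}H_x\varphi(y)=\int_F\frac{\varphi(z)\,dc}{|(c-x)(c-y)|}=\int_FK(x,y,z)\,\varphi(z)\,dz.
\]
Since $K$ is symmetric, the eigenfunction belonging to $\beta$ is a multiple of $b=|T|^{-1/2}\beta$. So \eqref{kont} holds for every $x$ with $T(x)\neq0$ and almost every $y$.

We also recall how $\Delta$ encodes the addition law. Let $x=X(u)$ and $y=X(u')$ be distinct, with $T(x)T(y)\neq0$, where $u,u'$ are points of $E_\delta$ over an algebraic closure of $F$. Put $z_\pm=X(u\pm u')$. If $Y=l(X)$ is the line through $u$ and $\pm u'$, then
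\[
T(c)-(c-x)(c-y)(c-z_\pm)=\delta\,l(c)^2,
\]
which has discriminant zero. Together with the addition formula, this gives
\begin{equation}\label{addition}
\Delta(x,y,z)=(x-y)^2(z-z_+)(z-z_-),\qquad z_+-z_-=-\frac{4\delta\,Y(u)Y(u')}{(x-y)^2}.
\end{equation}
In particular, the discriminant of $\Delta$ with respect to $z$ is $16\,T(x)T(y)$.

For each $\delta$, choose an open subgroup $\Lambda\subset E_\delta(F)$, put $Z=E_\delta(F)[2]+\Lambda$, and let $\U_\delta$ be the complement of $Z$. We take $\Lambda$ so small that $\U_\delta\supset X^{-1}(\Omega)$, and that $Z$ and all the sets $\{u:2u-u_0\in Z\}$ have Haar probability less than $1/10$. Call a pair $(u,u')$ \emph{generic} if $u,u',u\pm u'\in\U_\delta$.

Suppose that $x\in X(\U_\delta)$ and $y\in X(\U_{\delta'})$ with $\delta\neq\delta'$. Then $T(x)T(y)$ is not a square, so $\Delta(x,y,\cdot)$ has no zero in $\PP^1(F)$. Thus $K(x,y,\cdot)$ lies in $\mathcal D$, and by compactness it ranges over a finite set. By \eqref{orth} and \eqref{kont}, we have $b(x)b(y)=0$ for all such $x,y$, apart from finitely many $\beta$. We may therefore assume that $b$ is not identically zero on $X(\U_\delta)$ for exactly one $\delta$.

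Let $(u,u')$ be a generic pair, and put
\[
\alpha_\pm=-\delta\,Y(u)\,Y(\pm u')\,Y(u\pm u').
\]
By \eqref{addition}, as $e$ tends to the origin we have
\[
\Delta\big(x,y,X(u\pm u'+e)\big)=4\alpha_\pm\log e\cdot(1+o(1)),
\]
uniformly on the compact set of generic pairs. Choose an open subgroup $\Lambda'\subset\Lambda$, mapped isomorphically by $\log$ onto an ideal, that is so small that the following hold for all generic pairs:
\begin{itemize}
\item for $e\in\Lambda'$, the factor $1+o(1)$ is the square of a unit;
\item on each $\Lambda'$-coset in $\U_\delta$, the function $X$ is injective, and $Y$ is constant up to squares of units;
\item the two sets $X(u\pm u'+\Lambda')$ are disjoint.
\end{itemize}
The restriction of $K(x,y,\cdot)$ to the complement of these two sets lies in $\mathcal D$ and depends on $(u,u')$ in a locally constant way. By \eqref{orth}, it contributes nothing to \eqref{kont}, apart from finitely many $\beta$.

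On $\U_\delta$, expand $b\circ X$ as a finite sum $\sum_\kappa b_\kappa$ over the characters of $\Lambda'$, where
\[
b_\kappa(u+e)=\psi(\kappa\log e)\,b_\kappa(u)\qquad(e\in\Lambda').
\]
By \eqref{orth} once more, we may assume that $b_\kappa=0$ unless $|\kappa|$ exceeds any fixed bound. In particular, $\kappa$ and $-\kappa$ define different characters. In the two remaining parts of \eqref{kont}, we put $z=X(u\pm u'+e)$ and $\log e=\alpha_\pm\tau^2$. Then $K\,dz$ is the image of the measure $|Y(u\pm u')|\,d\tau$. By the definition of the Weil index, we obtain
\[
b(X(u))\,b(X(u'))=\sum_\pm\sum_\kappa\frac{\gamma(\kappa\alpha_\pm)}{|2\kappa\alpha_\pm|^{1/2}}\,|Y(u\pm u')|\,b_\kappa(u\pm u').
\]
Both sides are locally constant, so this holds for all generic pairs.

We now compare isotypic components under $\Lambda'\times\Lambda'$. First,
\begin{equation}\label{onefreq}
b_\kappa(u)\,b_{\kappa'}(u')=0
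\end{equation}
unless $\kappa'$ defines the same character as $\kappa$ or $-\kappa$. Second, the component of type $(\kappa,\kappa)$ says that
\[
\chi(u)=|2\kappa\delta\,Y(u)|^{1/2}\,b_\kappa(u)
\]
satisfies \eqref{proj}.

Choose $\kappa$ and $u_0\in\U_\delta$ with $\chi(u_0)\neq0$. The pair $(u,u_0-u)$ is generic for $u$ outside a set of measure less than $3/10$, and for these $u$ we have $\chi(u)\neq0$ by \eqref{proj}. Since $9/10<1$, every point of $\U_\delta$ is the sum of a generic pair of such points. So $\chi$ vanishes nowhere. Every $u'\in\U_\delta$ belongs to a generic pair, so \eqref{onefreq} shows that only $\pm\kappa$ occur in the expansion.

To see that $|\chi|=1$, put $h=\log|\chi|$ on $\U_\delta$ and $h=0$ elsewhere. For $u\in\U_\delta$, we have $h(u+u')-h(u')=h(u)$ for $u'$ outside a set of measure less than $3/10$. The left-hand side has mean zero, so $\frac7{10}|h(u)|\leq\frac6{10}\max|h|$. Thus $h=0$.

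Finally, $b_{-\kappa}(u)=b_\kappa(-u)$, because $X$ is even. Since $T(X(u))=\delta Y(u)^2$, we conclude that
\[
\beta(X(u))=\Big|\frac{Y(u)}{2\kappa}\Big|^{1/2}\big(\chi(u)+\chi(-u)\big)\qquad(u\in\U_\delta).
\]
The other points of $\Omega$ lie in the sets $X(\U_{\delta'})$ with $\delta'\neq\delta$, where $\beta$ vanishes. \qed

\begin{thebibliography}{BKPW}

\bibitem[AT]{AT} F. Ambrosino and J. Teschner, \emph{Analytic Langlands correspondence from SoV}, preprint, 2025.

\bibitem[BJN]{BJN} V. Blomer, S. Jana and P. D. Nelson, \emph{Local integral transforms and global spectral decomposition}, arXiv preprint, 2024.

\bibitem[BK]{BK} A. Braverman and D. Kazhdan, \emph{Automorphic functions on moduli spaces of bundles on curves over local fields: a survey}, Proceedings of the International Congress of Mathematicians, 2022.

\bibitem[BKPW]{BKPW} A. Braverman, D. Kazhdan, A. Polishchuk and K. F. Wong, \emph{Hecke operators for curves over non-archimedean local fields and related finite rings}, preprint, 2023.

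\bibitem[De]{De} J. Denef, \emph{The rationality of the Poincar\'e series associated to the $p$-adic points on a variety}, Invent. Math. \textbf{77} (1984), 1--23.

\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\mathrm{GL}(2)$}, Amer. J. Math. \textbf{105} (1983), 85--114.

\bibitem[EFK1]{EFK1} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. \textbf{172} (2023).

\bibitem[EFK2]{EFK2} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Analytic Langlands correspondence for $\PGL_2$ on $\PP^1$ with parabolic structures over local fields}, Geom. Funct. Anal. \textbf{32} (2022), 725--831.

\bibitem[EFK3]{EFK3} P. Etingof, E. Frenkel and D. Kazhdan, \emph{A general framework for the analytic Langlands correspondence}, preprint, 2023.

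\bibitem[Fr]{Fr} E. Frenkel, \emph{Affine algebras, Langlands duality and Bethe ansatz}, XIth International Congress of Mathematical Physics, International Press, 1995, 606--642.

\bibitem[Hi]{Hi} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem[JL]{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem[Ko]{Ko} M. Kontsevich, \emph{Notes on motives in finite characteristic}, Algebra, arithmetic, and geometry, Vol. II, Progr. Math. \textbf{270}, Birkh\"auser, 2009, 213--247.

\bibitem[KO]{KO} M. Kontsevich and A. Odesskii, \emph{Multiplication kernels}, Lett. Math. Phys. \textbf{111} (2021).

\bibitem[Sk]{Sk} E. K. Sklyanin, \emph{Separation of variables in the Gaudin model}, J. Soviet Math. \textbf{47} (1989), 2473--2488.

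\bibitem[Te]{Te} J. Teschner, \emph{Quantisation conditions of the quantum Hitchin system and the real geometric Langlands correspondence}, Geometry and Physics, Vol. I, Oxford University Press, 2018.

\bibitem[We]{We} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

\end{thebibliography}

\end{document}
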